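\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ep}{\varepsilon}
\newcommand{\Xr}{X_{\rm reg}}
\newcommand{\Ur}{U_{\rm reg}}
\newcommand{\Xo}{X^{\rm orb}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

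\title{Curvature of canonical metrics up to the boundary of the orbifold locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\omega$ be a singular K\"ahler--Einstein metric, or more generally a singular K\"ahler metric with adapted volume form, on a compact K\"ahler variety $X$ with log terminal singularities. Without any algebraicity assumption, we show that on the orbifold locus $\omega$ is an orbifold metric whose curvature grows at most polynomially at the boundary of that locus, and that the curvature is in $L^{2+\ep}$ on the whole of $X$. No single $\ep>0$ works for all K\"ahler--Einstein threefolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega_X)$ be a connected compact K\"ahler space of dimension $n\ge2$ with log terminal singularities. We fix a smooth hermitian metric $h$ on $K_X$, with adapted measure $\mu_h$, a real number $\lambda$, and a bounded $\omega_X$-psh function $\varphi$ such that
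\begin{equation}\label{MA}
(\omega_X+dd^c\varphi)^n=e^{-\lambda\varphi}\mu_h .
\end{equation}
For $\lambda=0$ this is the equation solved in \cite{EGZ} and studied in \cite{GPP}. Allowing $\lambda\neq0$ covers all singular K\"ahler--Einstein metrics. The current $\omega:=\omega_X+dd^c\varphi$ is a K\"ahler metric on $\Xr$ \cite{EGZ,BBEGZ}, and we write $\Rm$ for its curvature tensor.

Let $\Xo$ be the open set where $X$ has at most quotient singularities, and let $Z:=X\setminus\Xo$. One says that $\omega$ has orbifold singularities on $\Xo$ if it becomes a smooth K\"ahler metric in every uniformizing chart. The closest earlier results are the following.
\begin{enumerate}[label=$\bullet$]
\item Orbifold regularity was proved by Li and Tian \cite{LT} for projective $X$, see also \cite{GP}. Guenancia, Pan and P\u aun \cite[Theorem~A]{GPP} extended it to spaces with a locally trivial algebraic approximation.
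\item Koll\'ar and Ou \cite{KO} have since constructed, for any compact complex space, an orbifold modification which is an isomorphism over the locally trivial part of $\Xo$. On that part, this supplies the main ingredient of the method of \cite{LT}.
\item Guo, Song and Sturm \cite{GSS} proved that the completion of $(\Xr,\omega)$ is a noncollapsed RCD space homeomorphic to $X$, in which $X_{\rm sing}$ has Hausdorff codimension at least four.
\item If $\omega$ is a noncollapsed limit of smooth K\"ahler--Einstein metrics, then $\Rm\in L^2$ by the estimate of Jiang and Naber \cite{JN}.
\end{enumerate}

\medskip
Orbifold regularity is a statement about compact subsets of $\Xo$. Our aim is to replace it with estimates which hold up to $Z$, on every $X$. We write $d$ for the distance defined by $\omega$ and $d_A:=d(\cdot,A)$. For a coherent ideal $\cJ$, we denote by $\|\cJ\|$ a function locally comparable to the sum of the moduli of a set of generators. Statements involving $d_Z$ assume $Z\ne\emptyset$.

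\begin{bigthm}\label{thmA}
Let $\omega$ be a solution of \eqref{MA}.
\begin{enumerate}[label=\rm(\arabic*)]
\item The restriction $\omega|_{\Xo}$ has orbifold singularities.
\item There is a coherent ideal $\cJ\subset\mathcal O_X$, depending only on the complex space $X$ and trivial on $\Xo$, such that for every $k\ge0$
\[|\nabla^k\Rm|\le C_k\,\|\cJ\|^{-2k-4}\quad\text{on }\Xr .\]
In particular, there are $C,N>0$ such that
\begin{equation}\label{poly}
|\Rm|\le C\,d_Z^{-N}.
\end{equation}
\end{enumerate}
\end{bigthm}

Assertion (1) is \cite[Theorem~A]{GPP} without the approximation hypothesis. It is close to what the works above already give, and the emphasis here is on (2) and on its global consequence.

\begin{bigthm}\label{thmB}
Let $\omega$ be a solution of \eqref{MA}, and let $N>0$ satisfy \eqref{poly}. Then
\[\int_{\Xr}|\Rm|^p\,\omega^n<\infty\qquad\text{for all }1\le p<2+\frac2N .\]
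Moreover, for all $\gamma<2$ and $r\le1$,
\[\int_{\{d_Z<r\}}\omega^n\le Cr^6,\qquad \int_{\{d_Z<r\}\cap\Xr}|\Rm|^2\,\omega^n\le C_\gamma\, r^\gamma .\]
\end{bigthm}

Thus the curvature is always better than square integrable. Since $Z$ has real codimension at least six, one might hope that $N=2$ is always possible, which would give $\Rm\in L^p$ for all $p<3$. In fact, no exponent above $2$ is valid in general.

\begin{bigthm}\label{thmC}
For every integer $m>220$ there is a canonically polarized hypersurface $X\subset\mathbb P^4$, with a single singular point which is terminal, whose K\"ahler--Einstein metric has the following properties. The bound \eqref{poly} fails for $N<2m/11$, and $\Rm\notin L^p$ for $p>2+220/m$.
\end{bigthm}

\begin{rem}
At a node of a smoothable polarized Calabi--Yau threefold one has $|\Rm|\asymp d_Z^{-2}$ by \cite{HS}. So none of the exponents $2+2/N$, $6$ and $2$ in Theorem~\ref{thmB} can be increased in general. We do not prove the endpoint $\gamma=2$, and we do not determine the best $N$ for a given singularity.
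\end{rem}

\begin{rem}
The singularities in Theorem~\ref{thmC} are of type $A_{2m-1}$. They were suggested by the local Calabi--Yau metrics of Sz\'ekelyhidi \cite{Sz} and Hein--Naber, which contain very small Eguchi--Hanson bubbles; see also \cite{CS}. Our argument does not use these metrics, and its numerical constants are not optimized.
\end{rem}

\medskip
{\bf Strategy of the proof.} There are four steps.
\begin{enumerate}
\item We show that a $k$-dimensional analytic subset of $X$ is covered by $Cr^{-2k}$ balls of radius $r$. The tool is the peak section method of Donaldson and Sun \cite{DS}, cf.\ also \cite{LS,HaS,GSS}. We obtain the approximate sections from a Poincar\'e lemma for $1$-forms, so that no polarization and no regularity theory for tangent cones is needed.
\item The singular set is then removable for subsolutions of moderate growth, and all holomorphic tensors are locally bounded. This gives Theorem~\ref{thmA}(1). Related mean value arguments appear in \cite{GP,GPP,HaS}.
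\item Near a quotient singularity there are a holomorphic connection and a family of holomorphic tensors with finite stabilizer. By coherence, such objects exist near $Z$ as well, with poles of finite order. They take the place of coordinates in Calabi's third order estimate, in the form given in \cite{PSS}, and this yields Theorem~\ref{thmA}(2).
\item By the first step and \cite{CN15}, for $q<2$ the integral of $|\Rm|^q$ over $\{d_Z<r\}$ decays at a rate independent of $q$. Interpolating with \eqref{poly} carries us past the exponent $2$.
\end{enumerate}

\section{Preliminaries}

\noindent{\bf Convention.} We set $\Sigma:=X_{\rm sing}$ and $d^c:=\frac i2(\bar\partial-\partial)$. The Riemannian metric of $\omega$ is $g$, its connection is $\nabla=\nabla'+\nabla''$, and $\Delta=\operatorname{tr}\nabla^2$. Thus $\Delta\phi=2n$ if $\omega=dd^c\phi$. Norms refer to $g$, integrals are taken on the regular locus against the volume of $g$, and $\fint$ denotes an average. All radii are tacitly smaller than a fixed constant. The positive constants $c,C$ may depend on $(X,\omega)$, but not on the center or the radius of a ball.

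\begin{defi}[Orbifold locus]
A point belongs to $\Xo$ if it has a neighborhood $U\simeq V/\Gamma$, where $V\subset\C^n$ is a ball and $\Gamma\subset{\rm U}(n)$ is a finite group acting freely in codimension one. The quotient map $\varpi:V\to U$ is then \'etale over $\Ur$.
\end{defi}

The closed set $Z$ is contained in an analytic subset of codimension at least three, by \cite[Proposition~9.3]{GKKP} and \cite[Lemma~5.8]{GK}.

If $(z^a)$ is a local embedding of $X$ in an affine space, then \eqref{MA} gives
\begin{equation}\label{ric}
\Ric\,\omega=\lambda\omega+i\sum\vartheta_{a\bar b}(z)\,dz^a\wedge d\bar z^b,
\end{equation}
where the $\vartheta_{a\bar b}$ are smooth on the ambient space. By \cite[Theorem~1.2]{CCHSTT} we have
\begin{equation}\label{strict}
\omega\ge c\,\omega_X,\qquad\text{hence}\qquad|\Ric|\le C .
\end{equation}
After scaling $\omega$, we may therefore apply Theorem~1.1, Corollary~1.1 and \S2.2 of \cite{GSS}.

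\begin{thm}\cite{GSS}\label{rcd}
The distance of $(\Xr,g)$ extends to a distance $d$ on $X$ which defines its topology. With the volume measure, $(X,d)$ is a noncollapsed ${\rm RCD}(-K,2n)$ space for some $K>0$. There are $\chi_j\in C^\infty_c(\Xr,[0,1])$, eventually equal to $1$ on each compact subset of $\Xr$, with $\int|\nabla\chi_j|^2\to0$. The space $W^{1,2}(X)$ is the closure of $C_c^\infty(\Xr)$, and it contains every function on $\Xr$ of finite $W^{1,2}$ norm.
\end{thm}

In particular, for a function in $W^{1,2}_{\rm loc}$ it suffices to check the differential inequalities below on $\Xr$. We will use the following standard consequences.
\begin{enumerate}[label=(P\arabic*)]
\item The Bishop--Gromov and Laplacian comparison theorems hold \cite{St,Gi}, and $cr^{2n}\le\Vol B(y,r)\le Cr^{2n}$.
\item The scale invariant Poincar\'e and Sobolev inequalities hold on balls \cite{Ra,HK}. By Moser iteration, if $0\le w\in W^{1,2}_{\rm loc}(B(y,2r))$ and $\Delta w\ge-Ar^{-2}w$, then $\sup_{B(y,r)}w^2\le C_A\fint_{B(y,2r)}w^2$.
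\item If $u\in W^{1,2}_{\rm loc}(B(y,2r))$ and $u,\Delta u$ are bounded, then $|\nabla u|\le C(r^{-1}\sup|u|+r\sup|\Delta u|)$ on $B(y,r)$ \cite{Ji}.
\item If $\tau$ is a smooth tensor on $B(y,2r)\cap\Xr$ and $\tau,\Delta\tau$ are bounded, then
\[\fint_{B(y,r)}|\nabla\tau|^2\le C\big(r^{-2}\sup|\tau|^2+\sup|\tau|\sup|\Delta\tau|\big).\]
\end{enumerate}
To get (P4), integrate by parts against $\zeta^2\chi_j^2\tau$, where $\zeta$ is a radial cutoff, and let $j\to\infty$. The same computation shows that bounded nonnegative subsolutions on the regular locus are in $W^{1,2}_{\rm loc}$. By (P3) and (P4), holomorphic functions and local potentials of $\omega$ are locally Lipschitz for $d$.

Finally, we recall three results from Riemannian geometry in the form in which we apply them. The first and the third are local statements about smooth noncollapsed balls of bounded Ricci curvature. Set
\[r_\Rm(y):=\sup\{r\le1:\ B(y,r)\subset\Xr\text{ and }|\Rm|\le r^{-2}\text{ on }B(y,r)\},\]
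which is a $1$-Lipschitz function. We say that $B(y,s)$ is \emph{$\eta$-split} if it is $\eta s$-close, in the Gromov--Hausdorff sense, to the ball of radius $s$ about the vertex of a metric cone $\R^2\times C(Y)$.

\begin{thm}\label{riem}\
\begin{enumerate}[label=\rm(\arabic*)]
\item \cite{CN15} If $B(y,4s)\subset\Xr$ and $1\le q<2$, then $\fint_{B(y,s)}|\Rm|^q\le C_qs^{-2q}$.
\item \cite{CN13,ABS} Let $\rho<R$. The set of $y$ such that $B(y,s)$ is $\eta$-split for no $s\in[\rho,R]$ has volume at most $C_\eta(\rho/R)^{2n-1-\eta}$.
\item \cite{CCT,Ch} Assume that $n=3$ and that $\omega$ is Einstein. There is $\eta\in(0,\frac12)$ with the following property. If $s\le\eta$, $B(y,4s)\subset\Xr$, $B(y,s)$ is $\eta$-split and $\int_{B(y,s)}|\Rm|^2\le\eta s^2$, then $r_\Rm(y)\ge\eta s$.
\end{enumerate}
\end{thm}

\section{The size of analytic subsets}

We cover $X$ by finitely many Stein open sets $U$, each closed in a euclidean ball, on which $\omega=dd^c\phi$ with $\phi$ bounded. Choose $r_0$ so that every ball of radius $10r_0$ lies in one of them. Below, $y$ is any point with $B(y,5r_0)\subset U$.

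A \emph{scale} is a number $s=2^{-j}$ with $j\in\mathbb N$. To work \emph{at scale $s$} is to multiply $g,\omega$ and $\phi$ by $s^{-2}$. We then denote by $\varrho$ the rescaled distance from $y$, and set $B_t:=\{\varrho<t\}$. A property holds at \emph{almost all scales} if the number of exceptional scales is bounded independently of $y$.

\subsection{Peak functions}

The first lemma is due to Cheeger and Colding \cite{CC} in the smooth case. We indicate why their proof applies here.

\begin{lem}\label{cone}
Let $R\ge1$ and $0<\ep<\frac12$. At almost all scales $s$ we have $Rs\le r_0$ and $|\Ric|\le\ep$, and there is a Lipschitz function $b$ on $B_R$, smooth on the regular part, such that
\begin{equation}\label{b}
\Delta b=2n,\qquad|b-\tfrac12\varrho^2|\le\ep,\qquad\tfrac12|\nabla b|^2\le b+\ep,\qquad\int_{B_R}|\nabla^2b-g|^2\le\ep .
\end{equation}
\end{lem}

\begin{proof}
Let $\eta>0$. The Bishop--Gromov ratio is monotone and bounded. So at almost all scales we have $s\le\eta^2$, and this ratio varies by at most $\eta$ between $B_\eta$ and $B_{1/\eta}$. We work at such a scale and write $o(1)$ for quantities which tend to $0$ with $\eta$, for fixed $R$.

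By Laplacian comparison, $\nu:=(2n+o(1))\,d\!\Vol-\Delta(\varrho^2/2)$ is a nonnegative measure on $B_{6R}$. For a radial cutoff $\zeta$ we have
\[\int\zeta(\varrho)\,d\nu=\int\big(2n\zeta(\varrho)+\varrho\zeta'(\varrho)\big)+o(1).\]
The last integral would vanish if $\Vol B_t$ were proportional to $t^{2n}$, hence $\nu(B_{5R})=o(1)$.

Solve $\Delta b=2n$ with $u:=b-\varrho^2/2\in W^{1,2}_0(B_{4R})$. Moser iteration gives $|u|\le C_R$, and pairing $\Delta u$ with $u$ gives $\int|\nabla u|^2=o(1)$. By (P2) and (P3), on $B_{3R}$ we have $|\nabla b|\le C_R$ and $|u|=o(1)$. In particular $P:=\frac12|\nabla b|^2-b$ is bounded and is $o(1)$ in $L^2(B_{3R})$. With $E:=\nabla^2b-g$, Bochner's formula reads
\begin{equation}\label{P}
\Delta P=|E|^2+\Ric(\nabla b,\nabla b),\qquad\nabla P=E(\nabla b).
\end{equation}
Multiplying by $w^2$ and integrating by parts, we get
\begin{equation}\label{kato}
\|wE\|_{L^2}\le C_R\|w\|_{W^{1,2}}
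\end{equation}
for Lipschitz $w$ compactly supported in $B_{3R}\cap\Xr$. Using the $\chi_j$, we see that $E\in L^2_{\rm loc}(B_{3R})$ and $P\in W^{1,2}_{\rm loc}(B_{3R})$. As $\Delta P\ge-o(1)$, (P2) gives $P\le o(1)$ on $B_R$. Finally, integrate \eqref{P} against a cutoff of the form $\zeta(b)$, whose Laplacian is bounded by $C_R$. This gives $\int_{B_R}|E|^2=o(1)$.
\end{proof}

At these scales a form with small differential is close to an exact form, in the following sense.

\begin{lem}\label{poincare}
Assume that the conclusion of Lemma~\ref{cone} holds with $\ep$ small enough in terms of $R$. Let $\alpha=d^cu$, where $u$ is Lipschitz on $B_R$ and smooth on the regular part. For $t\le R$, set
\[I(t):=\inf\Big\{\int_{B_t}|\alpha-dv|^2e^{-b}:\ v\in W^{1,2}_{\rm loc}(B_t\cap\Xr,\R)\Big\}.\]
Then the infimum is attained by a smooth $v$, and
\begin{equation}\label{I}
I(t)\le8\int_{B_R}|d\alpha|^2e^{-b}+2^{1-(R-t)/4}\,I(R).
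\end{equation}
\end{lem}

\begin{proof}
The exact $L^2$ forms on $B_t\cap\Xr$ make up a closed subspace, so there is a minimizer $\beta=\alpha-dv$. It satisfies $\dv_b\beta=0$, where $\dv_b:=e^b\dv(e^{-b}\,\cdot\,)$. The Poincar\'e inequality for the truncations of $v$ shows that $v\in W^{1,2}_{\rm loc}(B_t)$. Since $g$ is K\"ahler, $\dv\alpha=0$. So $\tilde v:=e^{-b/2}v$ solves
\[\Delta\tilde v=\big(\tfrac14|\nabla b|^2-n\big)\tilde v-e^{-b/2}\langle db,\alpha\rangle .\]
Thus $\tilde v$ is smooth on the regular part. It is locally bounded on $B_t$ by Moser iteration, and then locally Lipschitz by (P3). Hence $\beta$ is locally bounded on $B_t$.

For a Lipschitz $1$-form $\theta$ compactly supported in $B_R\cap\Xr$, the weighted Bochner identity is
\[\int\big(|d\theta|^2+|\dv_b\theta|^2\big)e^{-b}=\int\big(|\nabla\theta|^2+|\theta|^2+(E+\Ric)(\theta,\theta)\big)e^{-b}.\]
Put $w=|\theta|$. H\"older's inequality, \eqref{b}, \eqref{kato} and Sobolev's inequality give
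\[\int|E|w^2\le\|E\|_{L^2}^{1/n}\,\|wE\|_{L^2}^{1-1/n}\,\|w\|_{L^{2+2/n}}^{1+1/n}\le C_R\,\ep^{1/(2n)}\int\big(|\nabla\theta|^2+|\theta|^2\big).\]
So for $\ep$ small, the right-hand side of the identity is at least $\frac12\int|\theta|^2e^{-b}$.

Assume $t+4\le R$, and let $\beta$ be the minimizer for $I(t+4)$. Let $\zeta$ be a cutoff equal to $1$ on $B_t$ and compactly supported in $B_{t+4}$, with $|\nabla\zeta|\le\frac13$. We take $\theta=\zeta\chi_j\beta$ and let $j\to\infty$. The terms containing $\nabla\chi_j$ disappear because $\beta$ is locally bounded. Since $|d\zeta\wedge\beta|^2+\langle d\zeta,\beta\rangle^2=|d\zeta|^2|\beta|^2$, we obtain
\[I(t)\le\int\zeta^2|\beta|^2e^{-b}\le4\int_{B_R}|d\alpha|^2e^{-b}+\tfrac49\,I(t+4).\]
As $I$ is nondecreasing, \eqref{I} follows by iteration.
\end{proof}

\begin{prop}\label{peak}
Let $\eta>0$. At almost all scales there is a holomorphic function $F$ on $U$ such that
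\[\big|\,|F|e^{-\phi/2}-e^{-\varrho^2/4}\big|\le\eta\]
on the ball $B(y,r_0)$ of the original metric.
\end{prop}

\begin{proof}
\emph{Step 1.} In the original metric, set
\[M(r):=r^{-2n-2}\inf_v\int_{B(y,r)}|d^c\phi-dv|^2 .\]
We claim that $M(r)\le C$ for all $r\le r_0$. Clearly $M(r)\le R^{2n+2}M(Rr)$ for $R\ge1$, and $M(r_0)\le C$ because $\phi$ is Lipschitz. Apply Lemma~\ref{poincare} at scale $s$ to $\alpha=d^c\phi$, with $t=1$. Here $d\alpha=\omega$, and $\int_{B_R}e^{-b}$ is bounded independently of $R$. Therefore
\[M(s)\le C+C\,2^{-R/4}R^{2n+2}M(Rs),\]
with $C$ independent of $R$. Fix a power $R_1$ of $2$ for which the last coefficient is at most $\frac12$. Then $M(s)\le C+\frac12M(R_1s)$ at almost all scales, while $M(s)\le R_1^{2n+2}M(R_1s)$ at the others. Iterating along a geometric sequence of ratio $1/R_1$ proves the claim.

\emph{Step 2.} Now take $R$ large, then $\ep$ small, and work at a scale given by Lemma~\ref{cone}. Let $\alpha=d^c(\phi-b)$. Then $|d\alpha|\le C|E|$, and $I(R)\le CR^{2n+2}$ by Step~1 and \eqref{b}. By \eqref{I}, $I(R/2)$ is as small as we wish. Let $v$ be the corresponding minimizer. Let $\zeta$ be a cutoff equal to $1$ on $B_{R/2-2}$ and compactly supported in $B_{R/2}$, with $|\nabla\zeta|\le1$. The function $\tilde F:=\zeta\,e^{(\phi-b)/2+iv}$ on $\Ur$ satisfies
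\[|\tilde F|^2e^{-\phi}=\zeta^2e^{-b},\qquad|\bar\partial\tilde F|^2e^{-\phi}\le C\big(|\nabla\zeta|^2+\zeta^2|\alpha-dv|^2\big)e^{-b},\]
because $\bar\partial\big((\phi-b)/2+iv\big)=-i(\alpha-dv)^{0,1}$. So $\int|\bar\partial\tilde F|^2e^{-\phi}$ is as small as we wish.

The manifold $\Ur$ carries a complete K\"ahler metric, and $dd^c\phi+\Ric\,\omega\ge\frac12\omega$. The H\"ormander--Demailly estimate \cite{De82} thus provides a holomorphic $F$ on $\Ur$ with
\[\int|F-\tilde F|^2e^{-\phi}\le C\int|\bar\partial\tilde F|^2e^{-\phi}.\]
It extends to $U$ by normality.

\emph{Step 3.} The functions $w_0:=|F|e^{-\phi/2}$ and $w_1:=|\partial F-F\partial\phi|e^{-\phi/2}$ are locally bounded on $U$. The Bochner formulas for a line bundle of curvature $\omega$ give $\Delta w_i\ge-Cw_i$ and $\Delta w_0^2\ge cw_1^2-Cw_0^2$, cf.\ \cite[Proposition~2.1]{DS}. Since $\int_Uw_0^2\le C$, an integration by parts and (P2) bound $w_0$ and $w_1$ on $B(y,2r_0)$, independently of $R$ and $\ep$. As $|\nabla w_0|\le Cw_1$, the function $w_0-\zeta e^{-b/2}$ has uniformly bounded gradient there. It is small in $L^2$, hence uniformly small on $B(y,r_0)$ by (P1). We conclude by \eqref{b}.
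\end{proof}

\begin{cor}\label{sep}
For every $y\in X$ and every small $r$ there is a holomorphic map $\Phi:B(y,3r)\to\C^l$, with $l\le C$, such that $\Phi(y)=0$, $|\Phi|\le C$, and $|\Phi|\ge1$ on the sphere $\{d(y,\cdot)=r\}$.
\end{cor}

\begin{proof}
Take $U\supset B(y,10r_0)$ and let $y'$ be on the sphere. We use Proposition~\ref{peak} with $\eta=\frac1{100}$. It gives functions $F_0,F_1$ peaked at $y$ and $F_2$ peaked at $y'$, at scales $s_0\in[3r,Cr]$ and $s_1,s_2\in[cr,r/4]$. The numbers $j_i:=s_i^2/\min(s_1,s_2)^2$ are bounded positive integers. The weights cancel in $G_i:=F_i^{j_i}/F_0^{j_0}$, so $G_1,G_2$ are holomorphic and bounded by $C$ on $B(y,3r)$. The function $G:=G_1(y)G_2-G_2(y)G_1$ vanishes at $y$. Since $e^{-4}+\eta<0.03$, we have
\[|G(y')|\ge\big(0.99^{j_1+j_2}-0.03^{j_1+j_2}\big)\,1.01^{-2j_0}\ge c .\]
By (P3), $|G|\ge c/2$ on a ball $B(y',c'r)$. By (P1), boundedly many such balls cover the sphere. Suitable multiples of the corresponding functions $G$ are the components of $\Phi$.
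\end{proof}

The next corollary is a variant of the H\"older estimates for $d$ in \cite{GSS,GSS2}.

\begin{cor}\label{loj}
If $\mathcal I$ is a coherent ideal on $X$ with zero set $A\neq\emptyset$, then $d_A\le C\|\mathcal I\|^a$ for some $a>0$.
\end{cor}

\begin{proof}
Let $\pi:Y\to X$ be a resolution. Suppose that $\pi$ maps a coordinate ball of center $\tilde y$ and radius $\rho$ into $B(y,3r)$, where $y=\pi(\tilde y)$. By the Schwarz lemma, $|\Phi\circ\pi|<1$ on the concentric ball of radius $c\rho$. The image of the latter is connected and misses the sphere of radius $r$, so it lies in $B(y,r)$. Starting from the uniform continuity of $\pi$ and iterating, we find that $\pi:Y\to(X,d)$ is H\"older continuous. It remains to apply the \L ojasiewicz inequality to $\mathcal I\cdot\mathcal O_Y$.
\end{proof}

\subsection{Covering numbers}

Let $W\subset X$ be an irreducible analytic subset of dimension $k$, and let $\pi:\widetilde W\to W$ be a resolution. The Bedford--Taylor product defines a finite measure $\nu_W:=\pi_*(\pi^*\omega)^k$. For $k=0$ this is a Dirac mass.

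\begin{prop}\label{mass}
We have $\nu_W(B(y,r))\ge cr^{2k}$ for $y\in W$. For every $\eta>0$ we have $\nu_W(B(y,r))\le C_\eta r^{2k-\eta}$ for $y\in X$.
\end{prop}

\begin{proof}
We may assume $k\ge1$. Recall that, $X$ being normal, a continuous function which is psh on the regular locus is psh.

Let $\Phi$ be as in Corollary~\ref{sep}. By (P3), $\phi-cr^2|\Phi|^2$ is psh on $B(y,2r)$. Hence
\[\nu_W(B(y,r))\ge cr^{2k}\int_{W\cap B(y,r)}(dd^c|\Phi|^2)^k .\]
The map $\Phi$ from $W\cap B(y,r)\cap\{|\Phi|<1\}$ to the unit ball is proper. It is finite because $U$ is Stein. Its image is a $k$-dimensional analytic set through $0$, so Lelong's inequality bounds the last integral from below.

For the upper bound, fix a small $\ep$. At almost all scales we have both a function $b$ as in \eqref{b}, with $R=4$, and a peak function $F$ of accuracy $\ep$. On $B_4$, the function $\psi_0:=\phi-\log|F|^2$ is a potential of $\omega$, and $|\psi_0-\varrho^2/2|\le C\ep$. Since $\psi_0-b$ is harmonic, (P3) gives $|\nabla(\psi_0-b)|\le C\ep$ on $B_2$. By \eqref{b}, for a suitable $C'$ the function $\psi:=\psi_0+C'\ep$ is positive and satisfies $\frac12|\nabla\psi|^2\le\psi$ on $B_2$. This says that $\log\psi$ is psh.

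The sets $\Omega_t:=B_1\cap\{\psi<t\}$ are relatively compact in $B_1$ for $t\le\frac12-C\ep$. For such $t$, Stokes' theorem gives
\[t^{-k}\int_{\pi^{-1}\Omega_t}(dd^c\psi\circ\pi)^k=\int_{\pi^{-1}\Omega_t}(dd^c\log\psi\circ\pi)^k,\]
cf.\ \cite[Chapter~III, \S5]{De}, and the right-hand side is nondecreasing in $t$. As $B_{1/2}\subset\Omega_{1/8+C\ep}$, at almost all scales we have
\[\nu_W(B(y,s/2))\le(1+C\ep)\,2^{-2k}\,\nu_W(B(y,s)).\]
We conclude by iteration, with $\ep$ small in terms of $\eta$.
\end{proof}

\begin{cor}\label{tubes}
An analytic subset of dimension at most $k$ is covered by $Cr^{-2k}$ balls of radius $r$. Moreover, for $s\le r$ and $\eta>0$,
\begin{equation}\label{tube}
\Vol\{d_\Sigma<s\}\le Cs^4,\qquad\Vol\{d_Z<r\}\le Cr^6,\qquad\Vol\{d_\Sigma<s,\ d_Z<r\}\le C_\eta\,s^4r^{2-\eta}.
\end{equation}
\end{cor}

\begin{proof}
By the lower bound in Proposition~\ref{mass}, an $r$-separated subset of $W$ has at most $Cr^{-2k}$ points. With (P1), this proves everything except the last estimate. To obtain it, cover $\{d_Z<2r\}$ by $Cr^{6-2n}$ balls of radius $3r$. Apply both bounds of Proposition~\ref{mass} to the components of $\Sigma$. They show that in each of these balls, an $s$-separated subset of $\Sigma$ has at most $C_\eta r^{-\eta}(r/s)^{2n-4}$ points. So the set in question is covered by $C_\eta r^{2-\eta}s^{4-2n}$ balls of radius $2s$.
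\end{proof}

\section{Orbifold singularities}

\subsection{Holomorphic tensors}

\begin{lem}\label{mean}
Let $w\ge0$ be locally Lipschitz and square integrable on $B(y,2r)\cap\Xr$, with $\Delta w\ge-Ar^{-2}w$ there. Assume that
\begin{equation}\label{growth}
\int_{B(y,2r)\cap\{d_\Sigma<s\}}w^2=O(s^2)\quad\text{as }s\to0 .
\end{equation}
Then $\sup_{B(y,r)}w^2\le C_A\fint_{B(y,2r)}w^2$. Condition \eqref{growth} holds if the integral of $w^2$ over balls of radius $s$ is uniformly $O(s^{2n-2})$.
\end{lem}

\begin{proof}
Let $\zeta$ be a Lipschitz cutoff supported in $B(y,2r)$, and let $\zeta_s:=\zeta\min\{1,(2d_\Sigma/s-1)_+\}$. Integration by parts gives
\[\int\zeta_s^2|\nabla w|^2\le C\int\big(|\nabla\zeta_s|^2+Ar^{-2}\zeta_s^2\big)w^2,\]
which stays bounded as $s\to0$. So $w\in W^{1,2}_{\rm loc}(B(y,2r))$, and (P2) applies. For the last assertion, cover $\{d_\Sigma<s\}$ by $Cs^{4-2n}$ balls of radius $2s$.
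\end{proof}

We write $T$ and $\Omega$ for the holomorphic tangent and cotangent bundles of $\Xr$.

\begin{prop}\label{tensors}
Let $U\subset X$ be open, and let $\sigma$ be a holomorphic section of $T^{\otimes q}\otimes\Omega^{\otimes m}$ on $\Ur$. Then $|\sigma|$ is locally bounded on $U$.
\end{prop}

\begin{proof}
Let $\varsigma$ be a local generator of $eK_X$ for some $e\ge1$. By \eqref{MA}, $|\varsigma|$ is bounded above and below. Since $T\simeq\Lambda^{n-1}\Omega\otimes K^{-1}$, we can view $\sigma^{\otimes e}\otimes\varsigma^q$ as a covariant tensor of norm comparable to $|\sigma|^e$. So we may assume $q=0$.

Then $\sigma$ is a section of the reflexive hull of $(\Omega^1_X)^{\otimes m}$. Locally, a power of the ideal of $\Sigma$ multiplies $\sigma$ into restrictions of ambient holomorphic tensors, and these are bounded by \eqref{strict}. Corollary~\ref{loj} gives $|\sigma|\le Cd_\Sigma^{-l}$ for some $l$. By \eqref{tube}, the function $w:=\log(3+|\sigma|^2)$ satisfies \eqref{growth}. Bochner's formula and \eqref{strict} give $\Delta w\ge-C\ge-Cw$. We conclude by Lemma~\ref{mean}.
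\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(1)]
Let $\varpi:V\to U$ be a uniformizing chart, with linear coordinates $u^i$ and euclidean metric $\omega_V$. The coefficients of the polynomial $\prod_{\gamma\in\Gamma}(t-\gamma^*du^i)$ are invariant symmetric differentials. They descend to $\Ur$, so they are bounded for $\varpi^*\omega$ after shrinking $V$. Therefore the root $du^i$ is bounded, that is, $\omega_V\le C\varpi^*\omega$.

We finish as in \cite{GPP}. The measure $\varpi^*\mu_h$ is a smooth positive volume form, so \eqref{MA} gives $\varpi^*\omega\le C\omega_V$. The potential of $\varpi^*\omega$ thus has bounded Laplacian, and it solves a Monge--Amp\`ere equation with positive H\"older continuous density. It is $C^{2,\alpha}$ by \cite[Theorem~1.1]{Wa}, and smooth by Schauder theory.
\end{proof}

\subsection{Curvature estimates}

Let $\iota:\Xr\to X$ be the inclusion. If a vector bundle on $\Xr$ is the restriction of a coherent sheaf on $X$, then its direct image under $\iota$ is the reflexive hull of that sheaf, hence is coherent. We denote by $A\cdot\sigma$ the action of $A\in\End T$ on tensors by derivations.

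\begin{defi}\label{ideal}
A germ $f\in\mathcal O_{X,x}$ belongs to $\cJ$ if the following holomorphic objects exist on $\Ur$, for some neighborhood $U$ of $x$.
\begin{enumerate}[label=(\alph*)]
\item A differential operator $D:\Omega\to\Omega\otimes\Omega$ such that $D(u\alpha)=f\,du\otimes\alpha+uD\alpha$.
\item Finitely many sections $\sigma_j$ of $\Omega^{\otimes m_j}$ and bundle maps $L_j:\Omega^{\otimes m_j}\to\End T$ such that $\sum_jL_j(A\cdot\sigma_j)=fA$ for all $A\in\End T$.
\end{enumerate}
\end{defi}

Condition (a) says that $f$ annihilates the Atiyah class of $\Ur$.

\begin{lem}\label{coherent}
The sheaf $\cJ$ is a coherent ideal, and $\cJ=\mathcal O_X$ on $\Xo$.
\end{lem}

\begin{proof}
The jet bundle $J^1\Omega$ is the restriction of a coherent sheaf of principal parts, and it contains $\Omega^{\otimes2}$. Condition (a) means that $f\cdot{\rm Id}$ lies in the image of the restriction map
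\[\iota_*\Hom(J^1\Omega,\Omega^{\otimes2})\to\iota_*\End(\Omega^{\otimes2}).\]
Condition (b) means that $f\cdot{\rm Id}$ lies in the sum over $m$ of the images of the maps
\[\iota_*\Omega^{\otimes m}\otimes\iota_*\Hom(\Omega^{\otimes m},\End T)\to\iota_*\End(\End T),\qquad\sigma\otimes L\mapsto\big(A\mapsto L(A\cdot\sigma)\big).\]
This sum is coherent, since increasing chains of coherent subsheaves of a coherent sheaf are locally stationary. So each of the two conditions defines a coherent ideal.

On a chart $V/\Gamma$, the flat connection of $V$ descends to $\Ur$ and gives (a) with $f=1$. Let $P_j$ be homogeneous generators of the ring of $\Gamma$-invariant polynomials, and set $\sigma_j:=P_j(du^1,\dots,du^n)$. A linear vector field which annihilates all the $P_j$ is zero, because the map $(P_j)$ is generically an immersion. So $A\mapsto(A\cdot\sigma_j)_j$ is an injective morphism of representations of $\Gamma$. An equivariant left inverse gives (b) with $f=1$.
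\end{proof}

\begin{prop}\label{curv}
Let $f$ and $U$ be as in Definition~\ref{ideal}, with $U$ embedded in an affine space by functions $z^a$. For every $U'\Subset U$ and $k\ge0$, we have $|f|^{2k+4}|\nabla^k\Rm|\le C$ on $U'\cap\Xr$.
\end{prop}

\begin{proof}
The constants depend on $U'$ and $k$. Each step is proved for all $U'$, and is then used on a larger set in the next step. We may assume $|f|\le1$ on the sets considered. The operator $D$ extends to all tensors by the Leibniz rule. By Proposition~\ref{tensors}, the tensors $\sigma_j,L_j,D\sigma_j,dz^a,D\,dz^a$ are locally bounded on $U$.

Let $y\in U'\cap\Xr$ with $\delta:=|f(y)|>0$. As $f$ is Lipschitz, we can choose $r=c\delta$ so that $\delta/2\le|f|\le2\delta$ on $B(y,8r)\Subset U$. We work on this ball. Below, $B$ denotes any ball of radius $s\le2r$ centered in $B(y,3r)$.

\emph{Step 1: the connection.} The operator $f^{-1}D$ is a holomorphic connection. So $\Psi:=\nabla'-f^{-1}D$ is a smooth section of $\Omega\otimes\End T$ on the regular locus, and $\nabla''\Psi$ is the curvature tensor up to sign. For a holomorphic tensor $\sigma$ we have $\nabla\sigma=f^{-1}D\sigma+\Psi\cdot\sigma$. Applying this to $dz^a$, and to the $\sigma_j$ together with (b), we get
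\begin{equation}\label{two}
|\nabla dz^a|\le C(|\Psi|+\delta^{-1}),\qquad|\Psi|\le C\delta^{-1}\sum_j|\nabla\sigma_j|+C\delta^{-2}.
\end{equation}
Since $|\Delta\sigma_j|\le C|\Ric||\sigma_j|\le C$, property (P4) yields
\[\fint_B|\Psi|^2\le C\delta^{-2}s^{-2}.\]
By the Bianchi identity, $g^{p\bar q}\nabla_p\nabla_{\bar q}\Psi=\pm\nabla'\Ric$. Exchanging the two derivatives produces a term $\Ric*\Psi$. By \eqref{ric} and \eqref{two}, it follows that
\begin{equation}\label{DPsi}
|\Delta\Psi|\le C(|\Psi|+\delta^{-1}).
\end{equation}
So $w:=|\Psi|+\delta^{-1}$ satisfies $\Delta w\ge-Cw$, and Lemma~\ref{mean} gives $w(y)\le C\delta^{-2}$. As $y$ is arbitrary,
\[|\Psi|+|\nabla dz^a|\le C|f|^{-2}.\]

\emph{Step 2: the curvature.} On a K\"ahler manifold the Bianchi identity gives, up to constants,
\[\Delta\Rm=\Rm*\Rm+\nabla''\nabla'\Ric .\]
Write $dz$ for any of the forms $dz^a,d\bar z^a$. We have $\nabla''dz^a=0$ and $\nabla''\nabla'dz^a=\Rm*dz^a$. So by \eqref{ric}, $\nabla''\nabla'\Ric$ is a combination, with smooth ambient coefficients, of the terms
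\begin{equation}\label{terms}
\Rm*dz*dz,\qquad\nabla dz*\nabla dz,\qquad\nabla dz*dz*dz,\qquad dz*dz*dz*dz .
\end{equation}
With Step 1 and \eqref{DPsi}, we obtain
\[\Delta|\Rm|\ge-C|\Rm|^2-C\delta^{-4},\qquad\Delta|\Psi|^2\ge c|\Rm|^2-C\delta^{-4}.\]
Hence $w:=|\Rm|+A|\Psi|^2+\delta^{-4}$ satisfies $\Delta w\ge-Cw$ if $A$ is a large constant. Applying (P4) to $\Psi$ gives $\fint_B|\Rm|^2\le C\delta^{-4}s^{-2}$. Lemma~\ref{mean} now yields $|\Rm|(y)\le C\delta^{-4}$.

\emph{Step 3: derivatives.} Put $\rho:=\delta^2$, $\tau_k:=(\nabla^k\Rm,\ \rho^{-1}\nabla^{k+1}dz)$ and $w_k:=|\tau_k|+\rho^{-k-2}$. We show by induction that $w_k\le C\rho^{-k-2}$. The case $k=0$ is done. Assume the bounds of order less than $k$. We use \eqref{terms}, the identity $\Delta dz=\Ric*dz$ and the commutation rule
\[\Delta\nabla\tau=\nabla\Delta\tau+\Rm*\nabla\tau+\nabla\Ric*\tau .\]
They show that $\Delta\tau_j$ involves $\Rm$ only up to order $j$ and $dz$ only up to order $j+1$, and that
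\[|\Delta\tau_j|\le C\rho^{-2}w_j\qquad\text{for }j\le k .\]
In particular $\Delta w_k\ge-C\rho^{-2}w_k$. Property (P4) for $\tau_{k-1}$ gives $\fint_Bw_k^2\le C\rho^{-2k-2}s^{-2}$ when $s\le\rho$. Lemma~\ref{mean} on a ball of radius $c\rho$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(2)]
Apply Proposition~\ref{curv} to local generators of $\cJ$, and use the compactness of $X$. The zero set of $\cJ$ is contained in $Z$ by Lemma~\ref{coherent}, so \eqref{poly} follows from Corollary~\ref{loj}.
\end{proof}

\section{Applications}

\subsection{Integrability of the curvature}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The volume estimate is part of \eqref{tube}. Set $A_r:=\Xr\cap\{r/2<d_Z\le r\}$, and note that $d_\Sigma\le r$ on $A_r$. Let $1\le q<2$ and $\eta>0$.

For $s=2^{-j}r$ with $j\ge0$, choose a maximal $\frac s{10}$-separated subset of $A_r\cap\{s/2<d_\Sigma\le s\}$. The balls of radius $\frac s{10}$ about its points cover this set and have bounded overlap. They lie in $\{d_\Sigma<2s,\ d_Z<2r\}$, and Theorem~\ref{riem}(1) applies to each of them. Using \eqref{tube} and summing over $j$, we get
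\[\int_{A_r}|\Rm|^q\le C_{q,\eta}\,r^{2-\eta}\sum_{j\ge0}(2^{-j}r)^{4-2q}\le C'_{q,\eta}\,r^{2-\eta}.\]
For $p\ge2$, \eqref{poly} then gives
\[\int_{A_r}|\Rm|^p\le C_{p,q,\eta}\;r^{2-\eta-N(p-q)}.\]
The exponent can be made arbitrarily close to $2-N(p-2)$, which is positive for $p<2+2/N$ and equals $2$ for $p=2$. We sum over dyadic values of $r$. Since $|\Rm|$ is bounded away from $Z$, both assertions follow.
\end{proof}

\subsection{Optimality}

Let $m>220$, and let $P$ be a general homogeneous polynomial of degree $2m$ in four variables. Consider
\[X:=\{x_0^{2m-2}(x_1^2+x_2^2+x_3^2)+P(x_1,x_2,x_3,x_4)=0\}\subset\mathbb P^4 .\]
By Bertini's theorem, the only singular point is $o=[1:0:0:0:0]$. By the splitting lemma, $(X,o)$ is isomorphic to the terminal singularity
\[\{x_1^2+x_2^2+x_3^2=z^{2m}\}\subset\C^4 .\]
Its link is simply connected, so $Z=\{o\}$. As $K_X$ is ample, $X$ carries a K\"ahler--Einstein metric $\omega$ \cite{EGZ}.

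\begin{lem}\label{bubble}
For every small $z_0\ne0$ there is a point $y$ near $o$ with $z(y)=z_0$ and $r_\Rm(y)\le C|z_0|^{m/11}$.
\end{lem}

\begin{proof}
Let $V_1:=x_2\partial_3-x_3\partial_2$, and define $V_2,V_3$ by cyclic permutation. Set
\[H:=-iV_3,\qquad E_\pm:=V_1\pm iV_2,\qquad\xi:=m\textstyle\sum x_j\partial_j+z\partial_z .\]
These holomorphic vector fields are tangent to $X$. They satisfy $[H,E_\pm]=\pm E_\pm$, $[E_-,E_+]=2H$ and $[H,\xi]=0$. By Proposition~\ref{tensors} they are bounded near $o$, and so is $dz$. The generator $\varsigma:=x_3^{-1}dx_1\wedge dx_2\wedge dz$ of $K_X$ has norm comparable to $1$.

The form $\omega$ is exact near $o$. So its restriction to the sphere $\{(z_0^mu,z_0):u\in S^2\subset\R^3\}$ vanishes at some point $y$. After a real rotation of the coordinates, which does not affect our bounds, we have $y=(0,0,z_0^m,z_0)$. The real parts of $V_1,V_2$ are tangent to the sphere, so ${\rm Im}\langle V_1,V_2\rangle(y)=0$. Therefore
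\[|E_+(y)|=|E_-(y)|=:a>0 .\]

Let $\rho:=\min\{|z_0|,r_\Rm(y)\}$. The metric is Einstein, so interior elliptic estimates on $B(y,\rho)$ show that the tensors above have $j$-th covariant derivatives $O(\rho^{-j})$ at $y$, for $j\le2$. For a holomorphic vector field $V$, let $A_V\in\End T_y$ be the map $v\mapsto-\nabla_vV$, and write $A_\pm:=A_{E_\pm}$. Differentiating the identity $[V,W]=\nabla_VW-\nabla_WV$ and using $H(y)=0$, we get
\begin{equation}\label{rep}
[A_H,A_\pm]=\pm A_\pm+O(a\rho^{-2}),\qquad[A_-,A_+]=2A_H+O(a\rho^{-2}).
\end{equation}
The same identity shows that $E_+(y),E_-(y),\xi(y)$ are eigenvectors of $A_H$ with eigenvalues $1,-1,0$. Hence
\begin{equation}\label{dec}
A_H^3=A_H,\qquad v=A_H^2v+z_0^{-1}dz(v)\,\xi(y)\quad\text{for }v\in T_y .
\end{equation}

We first bound $a$ from above. At $y$ one computes $\varsigma(E_+,E_-,\cdot)=-2iz_0^m\,dz$, so $|E_+\wedge E_-|\le C|z_0|^m$. If $w$ is the component of $E_-(y)$ orthogonal to $E_+(y)$, then $(A_H-1)w=-2E_-(y)$, whence $|w|\ge c\rho a$. Thus
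\begin{equation}\label{upper}
\rho a^2\le C|z_0|^m .
\end{equation}

Next we bound $a$ from below. Let $e:=E_+(y)/a$. By \eqref{rep}, $(A_H-2)A_+e=O(a\rho^{-2})$. By \eqref{dec}, $(A_H-2)^{-1}$ is a fixed quadratic polynomial in $A_H$, so $A_+e=O(a\rho^{-4})$. Similarly $A_HA_-e=O(a\rho^{-2})$. Differentiating $dz(E_-)=0$ gives $dz(A_-e)=O(a\rho^{-1})$. So $A_-e=O(a\rho^{-3})$ by \eqref{dec}. The last relation in \eqref{rep} now gives $2e=O(a\rho^{-5})$, that is, $a\ge c\rho^5$.

Together with \eqref{upper}, this shows that $\rho^{11}\le C|z_0|^m$. For small $z_0$ it follows that $\rho=r_\Rm(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The function $z$ is Lipschitz, so the points of Lemma~\ref{bubble} satisfy $d_Z(y)\ge c|z_0|$. If \eqref{poly} holds, then $r_\Rm(y)\ge c|z_0|^{\max(N,2)/2}$. This forces $N\ge2m/11$.

Now let $p>2$, let $\eta$ be as in Theorem~\ref{riem}(3), and let $t$ be small. Set $\rho:=\Lambda t^{m/11}$ and $R:=\rho^{1/20}$, where $\Lambda$ is a large constant. Since $m>220$, we have $R=o(t)$. Choose a $\Lambda\rho$-separated family of at least $ct^2\rho^{-2}$ points in the annulus $\{t\le|z|\le2t\}$, and let $y_i$ be the corresponding points of Lemma~\ref{bubble}. For $\Lambda$ large, the balls $B(y_i,\eta\rho/2)$ have the following properties: $r_\Rm<\eta\rho$ on each of them, and their images under $z$ are at mutual distance at least $\rho$. Any half of these balls has total volume at least $ct^2\rho^4$.

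The exceptional set of Theorem~\ref{riem}(2) has volume at most
\[C(\rho/R)^{9/2}=C\rho^{4+11/40}=o(t^2\rho^4).\]
So at least half of the balls contain a point $y_i'$ such that $B(y_i',s_i)$ is $\eta$-split for some $s_i\in[\rho,R]$. We have $B(y_i',4s_i)\subset\Xr$ and $r_\Rm(y_i')<\eta s_i$. By Theorem~\ref{riem}(3), $\int_{B(y_i',s_i)}|\Rm|^2>\eta s_i^2$, and H\"older's inequality gives
\[\int_{B(y_i',s_i)}|\Rm|^p\ge c\,s_i^{6-2p}\ge c\,s_i^2R^{4-2p}.\]

Select a disjoint subfamily of these balls whose fivefold enlargements contain all the $y_i'$. The values $z(y_i')$ are $\rho$-separated, so each enlarged ball contains at most $C(s_i/\rho)^2$ of these points. Hence $\sum s_i^2\ge ct^2$ over the subfamily, and
\[\int_{\Xr}|\Rm|^p\ge c\,t^2R^{4-2p}=c'\,t^{2-(p-2)m/110}.\]
If $p>2+220/m$, the right-hand side tends to infinity as $t\to0$.
\end{proof}

\end{document}
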